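# Mumford relations for principal bundles and the Toda lattice

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $C$ be a smooth projective complex curve of genus $g$, and $G$ an almost simple complex algebraic group of rank $n$. Atiyah and Bott [AB] showed that the cohomology of the stack of semistable $G$-bundles of given topological type is generated by the Künneth components $a_j,\ b_j^k,\ f_j$ of the characteristic classes of the universal bundle. This ring is also the equivariant cohomology of the space of flat connections for the compact form of $G$. The purpose of this paper is to determine the relations among the generators, for every group, topological type and genus.

For vector bundles the problem has a long history. In rank two and odd degree Mumford proposed a set of relations, which Kirwan [Kr] proved to be complete. A recursive description followed in [Ba], [KN], [ST], [Z], and Kiem [Ki] treated even degree. Earl and Kirwan [EK] found a complete set for all coprime ranks and degrees. For genus one see also [Gr].

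For other groups the Betti and Hodge numbers are known ([AB], [LR], [LS]), as are Witten's integration formulae ([W], [M], [TW]). When the ring satisfies Poincaré duality such formulae determine the relations implicitly. Outside the coprime case in type A, however, there are strictly semistable bundles, and the ring is infinite-dimensional. As far as we know, no explicit complete set of relations has been given for the spin, orthogonal, symplectic or exceptional groups in general.

Our answer is expressed through the Toda lattice of the Langlands dual group. This is a system of $n$ commuting polynomial Hamiltonians $H_j(x,q)$, where $q_i=e^{t_i}$, which deform the basic invariants of the Weyl group $W$. The equations $H_j(x,q)=a_j$ have $|W|$ power series solutions $x=\sum_\nu x_\nu(q)a^\nu$, which we call *branches*. On each branch put
$$
S=\sum_\nu \frac{\langle 2\rho,x_\nu(q)\rangle}{1-|\nu|}\,a^\nu,
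\qquad
J=\det\Bigl(\frac{\partial H}{\partial x}\Bigr),
$$
where $|\nu|=\sum\nu_j\deg H_j$. For a cocharacter $d$ we then form the constant term in $q$
$$
R_d=\operatorname{CT}_q\ \sum_{\rm branches} q^d\,J^{g-1}\exp\Bigl(-\int_C S(\mathbf a,\mathbf t)\Bigr). \tag{1}
$$
Here $\mathbf a$ denotes the characteristic classes of the universal bundle, and $\mathbf t$ is an auxiliary class on $C$ with degree zero part $t$. (The notation is explained fully in section 4.1.)

The main result is theorem 5.3. *The coefficients of the series $R_d$, as $d$ runs over the degrees of destabilising Borel reductions, span the space of all relations.* The same series give the relations on the moduli space of stable bundles. The list is explicit but infinite, and we do not extract a minimal set from it.

In section 2 we show that all relations are direct images of abelian classes from Drinfeld's compactification of the stack of Borel bundles. These direct images satisfy a recursion, derived in section 3 and solved over split bundles in section 4. In section 5 we pass from split bundles to formula (1). Section 6 recovers the classical rank two relations and spells out the case of odd orthogonal and spin groups.

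The connection between the Toda lattice and *rational* curves in flag varieties is due to Givental and Kim [GK], [Km]; see also [Br]. The idea of obtaining a recursion from the boundary divisor is taken from the genus zero work of Braverman and Finkelberg [BF]. The shape of (1), a sum over critical points weighted by the $(g-1)$-st power of a Jacobian, is familiar from the Vafa–Intriligator formula and from [W], [TW].

## 2. Bundles and their Borel reductions

In this section we shall construct a spanning set for the relations geometrically. Cohomology has complex coefficients throughout, and any genus $g\ge0$ is allowed.

### 2.1 The generators

Fix a maximal torus and a Borel subgroup $T\subset B\subset G$, the roots of $B$ being positive. Let $\Lambda$ be the cocharacter lattice and $\mathfrak t=\Lambda\otimes\mathbf C$. The simple coroots $\alpha_i^\vee$ generate a sublattice $\Lambda_0$ and a monoid $\Lambda_+$. We write $\varpi_i$ for the fundamental weights and $\rho$ for their sum.

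Choose homogeneous generators $P_1,\dots,P_n$ of $\mathbf C[\mathfrak t]^W$, of degrees $n_j\ge2$, with $P_1(x)=\frac12(x,x)$ an invariant quadratic form. Put $m_i=P_1(\alpha_i^\vee)\neq0$.

A topological type is a coset $c\in\Lambda/\Lambda_0=\pi_1(G)$. Let $\mathcal M$ be the stack of all $G$-bundles of type $c$. Let $1,\gamma_1,\dots,\gamma_{2g},\omega$ be a basis of $H^*(C)$, where $\omega$ is the class of a point. The characteristic class of the universal bundle corresponding to $P_j$ is written
$$
\mathbf a_j=a_j+\mathbf b_j+f_j\,\omega,\qquad \mathbf b_j=\sum_k b_j^k\gamma_k .
$$
By [AB], the ring $\mathcal A=H^*(\mathcal M)$ is the free graded-commutative algebra on the $a_j,b_j^k,f_j$, and restriction to the semistable locus $\mathcal M^{ss}$ is surjective. Since the generators are Künneth components of algebraic classes, $H^k(\mathcal M)$ is pure of weight $k$.

The stack of $T$-bundles of degree $d\in\Lambda$ is $\mathrm{Bun}_T^d=\mathrm{Pic}_T^d\times BT$, where $\mathrm{Pic}^d_T$ is a product of $n$ Jacobians. Its cohomology is freely generated by the components of the $\mathfrak t$-valued first Chern class
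$$
\mathbf x=x+\boldsymbol\xi+d\,\omega .
$$

We shall use $T$-bundles in two ways: as quotients of Borel reductions, and as split $G$-bundles. In the second role we denote the degree by $\lambda\in c$ and the first Chern class by $\boldsymbol\varphi=\varphi+\boldsymbol\psi+\lambda\omega$. The natural map $\iota_\lambda:\mathrm{Bun}_T^\lambda\to\mathcal M$ satisfies $\iota_\lambda^*\mathbf a_j=P_j(\boldsymbol\varphi)$.

**2.1 Lemma.** *An element of $\mathcal A$ killed by $\iota_\lambda^*$ for all $\lambda\in c$ is zero.*

*Proof.* Its pull-back is a polynomial in $\varphi,\boldsymbol\psi,\lambda$. This vanishes for $\lambda$ in a coset of a lattice, and hence identically. But where $\varphi$ is regular, the substitution $\mathbf a=P(\boldsymbol\varphi)$ is a locally invertible change of even and odd variables. $\Box$

### 2.2 Drinfeld's compactification

The stack $\mathrm{Bun}_B^d$ of $B$-bundles of degree $d\in c$ is smooth, irreducible and of finite type. Its dimension is $(g-1)\dim B-\langle2\rho,d\rangle$. Its projection to $\mathrm{Bun}_T^d$ is a composite of torsors under vector bundle stacks, and so induces an isomorphism in cohomology.

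Let $X^d$ be Drinfeld's compactification, with its reduced structure. We need the following properties, proved in [BG] for simply connected groups and in [S, §7] in general.

1. $X^d$ contains $\mathrm{Bun}_B^d$ as a dense open substack. The natural maps extend to $r:X^d\to\mathrm{Bun}_T^d$ and to a proper schematic map $p:X^d\to\mathcal M$.

2. For $\beta=\sum\beta_i\alpha_i^\vee\in\Lambda_+$, let $C^{(\beta)}=\prod C^{(\beta_i)}$ be the variety of $\Lambda_+$-valued divisors $D$ of degree $\beta$. There is a finite map over $\mathcal M$
$$
j_\beta:C^{(\beta)}\times X^{d+\beta}\to X^d,
$$
which replaces the $T$-bundle $F$ by $F(-D)$. These maps stratify $X^d$ by the locally closed substacks $C^{(\beta)}\times\mathrm{Bun}_B^{d+\beta}$.

In any given cohomological degree we may replace $\mathcal M$ by a sufficiently large open substack $U$ of finite type. This is a quotient stack, so equivariant Borel–Moore homology and intersection theory [EG] apply. We can therefore define
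$$
\Phi_d:H^*(\mathrm{Bun}_T^d)\to\mathcal A,\qquad \Phi_d(h)=p_*\bigl(r^*h\cap[X^d]\bigr).
$$
This map raises degree by $2(g-1)\dim G/B+2\langle2\rho,d\rangle$.

Line subbundles of the members of a bounded family of vector bundles have degree bounded above. Hence the numbers $\langle\varpi_i,d\rangle$ are bounded above for reductions of bundles in $U$. It follows that $X^d$ has only finitely many strata over $U$. Since the degree of $\Phi_d(h)$ determines $\langle 2\rho,d\rangle$, we also obtain:

**2.2 Lemma.** *For fixed homogeneous $h$ and fixed $k$, there are only finitely many $d$ for which $\Phi_d(h)$ is a nonzero class of degree $k$.*

### 2.3 Completeness

**2.3 Proposition.** *Let $\mathcal D\subset c$ satisfy $\mathcal D+\Lambda_+\subset\mathcal D$. Suppose that the set $\mathcal Z$ of bundles admitting a Borel reduction with degree in $\mathcal D$ is closed. Then the kernel of $\mathcal A\to H^*(\mathcal M\setminus\mathcal Z)$ is $\sum_{d\in\mathcal D}\operatorname{im}\Phi_d$.*

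*Proof.* By property 2, $\mathcal Z$ is the union of the closed sets $p(X^d)$, $d\in\mathcal D$. This gives one inclusion.

For the other we use Deligne's theory of weights [D]. Write $\bar H_k=W_{-k}H_k^{BM}$ for the lowest weight part of Borel–Moore homology. For a closed subspace $Y'\subset Y$, the sequence
$$
\bar H_k(Y')\to\bar H_k(Y)\to\bar H_k(Y\setminus Y')\to0 \tag{2}
$$
is exact. It follows that a proper surjection induces a surjection on $\bar H_k$. Indeed, one restricts to a generically finite multisection, uses the transfer over a dense open set, and concludes by Noetherian induction. Both facts pass to quotient stacks by finite-dimensional approximation.

Fix a cohomological degree, and restrict all stacks to a suitable $U$. The cohomology of $U$ in this degree is pure, so by (2) the kernel in question is the image of $\bar H_*(\mathcal Z)$. As $\mathbf C$ is uncountable, finitely many of the sets $p(X^d)$ cover $\mathcal Z$. The kernel is therefore spanned by the images of the groups $\bar H_*(X^d)$, $d\in\mathcal D$.

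Each stratum of $X^d$ is now an open substack of the smooth stack $C^{(\beta)}\times\mathrm{Bun}_B^{d+\beta}$. By (2), its $\bar H_*$ is spanned by restrictions of classes $v\otimes r^*h$, where $v\in H^*(C^{(\beta)})$ and $h\in H^*(\mathrm{Bun}_T^{d+\beta})$. Such a class extends to the closure of the stratum as
$$
j_{\beta*}\bigl((v\otimes r^*h)\cap[C^{(\beta)}\times X^{d+\beta}]\bigr).
$$
By (2) and induction over the strata, these extensions span $\bar H_*(X^d)$. The direct image under $p$ of the displayed class is $\bigl(\int v\bigr)\Phi_{d+\beta}(h)$, and $d+\beta\in\mathcal D$. $\Box$

It remains to compute the maps $\Phi_d$.

## 3. A recursion

### 3.1 The boundary divisor

The stratum of $X^d$ indexed by $\beta$ has codimension $\sum\beta_i$. So the boundary has $n$ irreducible divisorial components $D_i$, and $j_i=j_{\alpha_i^\vee}$ maps $C\times X^{d+\alpha_i^\vee}$ birationally onto $D_i$. The next lemma is a homological form of the description of the boundary by determinant line bundles (compare [BF]).

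**3.1 Lemma.** *In the Borel–Moore homology of $X^d$,*
$$
\Bigl(\int_CP_1(\mathbf x)-f_1\Bigr)\cap[X^d]=\sum_i m_i[D_i].
$$

*Proof.* Over $\mathrm{Bun}_B^d$ we have $\mathbf a_1=P_1(\mathbf x)$, so the left side is a linear combination of the $[D_i]$. To find the coefficient of $[D_i]$, restrict to the open substack $X_i=\mathrm{Bun}_B^d\cup D_i^\circ$, where $D_i^\circ$ is the stratum indexed by $\alpha_i^\vee$.

On $X_i$ there is a genuine reduction to the minimal parabolic $Q_i\supset B$ belonging to $\alpha_i$. A point of $X_i$ consists of a $Q_i$-bundle, a rank two bundle $V$ lifting the associated $PGL_2$-bundle, and a section $\sigma$ of $V$ with at most one zero, counted with multiplicity.

Put $K=V/\sigma\mathcal O$. The deformations of $(V,\sigma)$ are unobstructed, with tangent space $\operatorname{Ext}^1(K,V)$. At a zero of $\sigma$ this space surjects onto the local $\operatorname{Ext}^1$, which is the fibre of $V$. Moreover $\mathrm{Bun}_{Q_i}\to\mathrm{Bun}_{PGL_2}$ is smooth. Hence $X_i$ is smooth, the universal section vanishes transversally on $X_i\times C$, and
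$$
\int_Cc_2(V)=[D_i^\circ].
$$

Let $\boldsymbol\varphi$ denote the formal Chern root of the Levi quotient of the $Q_i$-bundle. It agrees with $\mathbf x$ modulo $\alpha_i^\vee$, and the Chern roots of $V$ are $\frac12(-\alpha_i(\mathbf x)\pm\alpha_i(\boldsymbol\varphi))$. Therefore
$$
P_1(\mathbf x)-\mathbf a_1=\tfrac14m_i\bigl(\alpha_i(\mathbf x)^2-\alpha_i(\boldsymbol\varphi)^2\bigr)=m_i\,c_2(V).
$$

Finally, $[D_i^\circ]\ne0$ in $H^2(X_i)$. This follows from the Gysin sequence, because $H^1(\mathrm{Bun}_B^d)$ comes from $\mathrm{Bun}_T^d$ and so extends to $X_i$. The coefficient is thus $m_i$. $\Box$

### 3.2 The generating function

Introduce a $\mathfrak t^*$-valued class
$$
\mathbf t=t+\boldsymbol\tau+s\,\omega,\qquad\boldsymbol\tau=\sum_k\tau^k\gamma_k,
$$
in which $t,s$ are even variables and the $\tau^k$ are odd. Write $q^d=e^{\langle t,d\rangle}$ and $q_i=q^{\alpha_i^\vee}$. We define
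$$
Z=\sum_{d\in c}\Phi_d\Bigl(\exp\Bigl(-\int_C\langle\mathbf t,\mathbf x\rangle\Bigr)\Bigr)=\sum_{d\in c}q^{-d}Z_d .
$$
Each $Z_d$ is a power series in $s,\tau$ whose coefficients span $\operatorname{im}\Phi_d$.

Let $\Delta$ be the constant coefficient second order operator in $t,\tau,s$ which multiplies $\exp(-\int_C\langle\mathbf t,\mathbf x\rangle)$ by $\int_CP_1(\mathbf x)$. It is the sum of $(\partial_t,\partial_s)$ and a second order operator in the odd variables.

**3.2 Proposition.** *The generating function satisfies*
$$
(\Delta-f_1)Z=\Bigl(\sum_im_i\int_Ce^{\langle\mathbf t,\alpha_i^\vee\rangle}\Bigr)Z. \tag{3}
$$

*Proof.* Pull-back by $j_i$ replaces $\mathbf x$ by $\mathbf x-\alpha_i^\vee\delta$, where $\delta$ is the class of the diagonal in $C\times C$. It therefore multiplies $\exp(-\int_C\langle\mathbf t,\mathbf x\rangle)$ by the class $e^{\langle\mathbf t,\alpha_i^\vee\rangle}$ on the new factor $C$. Now cap lemma 3.1 with this exponential, apply $p_*$ and sum over $d$. $\Box$

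To solve (3) we shall need one calculation. A function of even classes such as $\boldsymbol\varphi$ and $\mathbf t$ is always understood as its finite Taylor expansion about their $H^0(C)$-components. We write $\nabla^2=(\partial_t,\partial_t)$.

**3.3 Lemma.** *For functions $A(\varphi,t)$ and $F(\varphi,t)$, put $E=\exp(-\int_CF(\boldsymbol\varphi,\mathbf t))$. Then*
$$
\Delta(AE)=\Bigl(A\int_CP_1\bigl(\partial_tF(\boldsymbol\varphi,\mathbf t)\bigr)-(\partial_tA,\partial_tF)+(g-1)A\,\nabla^2F\Bigr)E,
$$
*where $A$ and the last two terms are evaluated at $(\varphi,t)$.*

*Proof.* The operator $\Delta$ is half the Laplacian of the graded vector space $\mathfrak t^*\otimes H^*(C)$, equipped with the Poincaré pairing. For this pairing the gradient of $\int_CF$ is $\partial_tF(\boldsymbol\varphi,\mathbf t)$ and the gradient of $A$ is $\omega\,\partial_tA$. These account for the first two terms. Also $\Delta A=0$, since $A$ does not involve $s$ or $\tau$.

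The Laplacian of $\int_CF$ is the supertrace of multiplication by $\nabla^2F(\boldsymbol\varphi,\mathbf t)$ on $H^*(C)$. This equals $(2-2g)\nabla^2F(\varphi,t)$, which gives the last term. $\Box$

## 4. The Toda lattice

### 4.1 Preliminaries

Regard $\mathfrak t$ as the Cartan subalgebra of the dual Lie algebra $\mathfrak g^\vee$, with Chevalley generators $e_i^\pm$. Extend the $P_j$ to invariant polynomials on $\mathfrak g^\vee$. The Toda Hamiltonians are
$$
H_j(x,q)=P_j\Bigl(x+\sum_i(e_i^-+\kappa_iq_ie_i^+)\Bigr),
$$
where the nonzero constants $\kappa_i$ are chosen so that $H_1=P_1(x)-\sum m_iq_i$. We have $H_j(x,0)=P_j(x)$, and $H_j$ is homogeneous of degree $n_j$ when $\deg x=1$ and $\deg q_i=2$.

It follows that $\mathbf C[x,q]$ is free of rank $|W|$ over $\mathbf C[H,q]$. Any homogeneous polynomials in $x$ which give a basis of the coinvariant algebra form a basis.

We use two theorems of Kostant ([K1]; see also [K2]):

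- the $H_j$ Poisson commute, $x$ being the momentum conjugate to $t$;
- the scheme $Y_0=\{H_1=\dots=H_n=0\}\subset\mathfrak t\times(\mathbf C^*)^n$ is smooth and irreducible.

Put $J=\det(\partial H/\partial x)$, and $u_\alpha=-\alpha(\varphi)$ for each positive root $\alpha$. We normalise the volume form on $\mathfrak t$ so that $J(\varphi,0)=\prod_{\alpha>0}u_\alpha$.

For general $q$ the fibre of $Y_0$ consists of $|W|$ reduced points. Through each of them passes a unique *branch*, that is, a solution $x=\sum_\nu x_\nu(q)a^\nu$ of $H(x,q)=a$. With $|\nu|=\sum\nu_jn_j$, which is never 1, we set
$$
S(a,t)=\sum_\nu\frac{\langle2\rho,x_\nu(q)\rangle}{1-|\nu|}\,a^\nu .
$$
We shall see that $\partial_tS=x$. So the exponent in (1) is given by
$$
\int_CS(\mathbf a,\mathbf t)=\sum_jf_j\frac{\partial S}{\partial a_j}+\langle s,x\rangle+\frac12\int_C\Bigl(\sum_j\mathbf b_j\frac{\partial}{\partial a_j}+\boldsymbol\tau\cdot\partial_t\Bigr)^2S .
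$$

When $d\notin\Lambda_0$ the monomial $q^d$ has fractional exponents. We shall see in lemma 5.1 that it nevertheless has a single-valued determination on $Y_0$. Since $Y_0$ is irreducible, this is unique up to a root of unity, which does not affect the relations. In (1), $q^d$ is evaluated at the point $(x_0(q),q)\in Y_0$ belonging to the branch.

### 4.2 The solutions near $q=0$

The Hamilton–Jacobi equation
$$
P_1(\partial_tF)-\sum_im_iq_i=P_1(\varphi) \tag{4}
$$
has a unique solution of the form
$$
F(\varphi,t)=\langle t,\varphi\rangle+\sum_{\alpha>0}(u_\alpha\log u_\alpha-u_\alpha)+\sum_{0\ne\beta\in\Lambda_+}k_\beta(\varphi)\,q^\beta .
$$
Indeed, (4) expresses $(\varphi,\beta)k_\beta$ in terms of earlier coefficients. It shows that $k_\beta$ is a rational function, homogeneous of degree $1-\langle2\rho,\beta\rangle$. Put $y(\varphi,q)=\partial_tF=\varphi+O(q)$.

**4.1 Lemma.** *We have $H_j(y,q)=P_j(\varphi)$ for all $j$. Moreover $J=J(y,q)$ satisfies*
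$$
(\partial_tJ,\partial_tF)=J\,\nabla^2F.
$$

*Proof.* The graph of $\partial_tF$ is Lagrangian and lies in a level set of $H_1$. So the Hamiltonian vector field of $H_1$ is tangent to it, and there equals $(y,\partial_t)$. Hence $(y,\partial_t)$ kills $H_j(y,q)$. But $(y,\partial_t)q^\beta$ is $(\varphi,\beta)q^\beta$ plus higher terms, so $H_j(y,q)$ equals its constant term.

Differentiating this identity gives $J\det M=\prod u_\alpha$, where $M=\partial y/\partial\varphi$. Differentiating (4) in $\varphi$ and then in $t$ gives $(y,\partial_t)M=-(\partial_t^2F)M$. Therefore $(y,\partial_t)\log\det M=-\nabla^2F$, which is the second assertion. $\Box$

Thus $y_w=y(w\varphi,q)$, for $w\in W$, are the $|W|$ solutions of $H(x,q)=P(\varphi)$ near $q=0$. By the implicit function theorem these series, and hence $F$, converge for regular $\varphi$ and small $q$.

### 4.3 Restriction to split bundles

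**4.2 Proposition.** *For every $\lambda\in c$,*
$$
\iota_\lambda^*Z=\sum_{w\in W}J(y_w,q)^{g-1}\exp\Bigl(-\int_CF(w\boldsymbol\varphi,\mathbf t)\Bigr). \tag{5}
$$

Note that no logarithms remain on the right, since they contribute integral powers of the roots.

*Proof.* The fibre product $X^d\times_{\mathcal M}\mathrm{Pic}_T^\lambda$ is a proper $T$-scheme. Since $\iota_\lambda$ is a representable map of smooth stacks, this scheme carries the refined pull-back of $[X^d]$. The class $\iota_\lambda^*\Phi_d(h)$ is obtained by capping it with $r^*h$ and pushing forward to $\mathrm{Pic}_T^\lambda$. We extend scalars to $\mathbf C(\varphi)$ and apply the localisation theorem [EG].

A $T$-fixed point over a split bundle is one of its $|W|$ obvious Borel reductions, modified by a divisor. The part of the fixed locus belonging to $w$ is empty unless $\beta=w\lambda-d$ lies in $\Lambda_+$, and on this part $x-w\varphi$ is nilpotent. Consequently $\iota_\lambda^*Z=\sum_wZ^w$, where
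$$
Z^w=e^{-\langle s,w\varphi\rangle}\sum_{\beta\in\Lambda_+}q^{\beta-w\lambda}Z^w_\beta \tag{6}
$$
and each $Z^w_\beta$ is a polynomial in $s,\tau$ with coefficients in $H^*(\mathrm{Pic}_T^\lambda)\otimes\mathbf C(\varphi)$.

The exponentials in (6) are linearly independent over polynomials in $s$, so each $Z^w$ satisfies (3) separately. On the term indexed by $\beta$, the operator $\Delta-\iota_\lambda^*f_1$ acts as the scalar
$$
(w\varphi,w\lambda-\beta)-(\varphi,\lambda)=-(w\varphi,\beta)
$$
plus a locally nilpotent operator. It is therefore invertible for $\beta\neq0$. So *a solution of (3) of the form (6) is determined by its term $\beta=0$.*

The $w$-th summand of (5) has the form (6), and it satisfies (3) by lemma 3.3, equation (4) and lemma 4.1. It remains only to compare the leading terms.

When $\beta=0$ the fixed component is a copy of $\mathrm{Pic}_T^\lambda$ lying over $\mathrm{Bun}_B^d$. Near it, the refined pull-back is the virtual class defined by the relative tangent complex of $\mathrm{Bun}_B^d\to\mathcal M$. Along the component this complex is $\bigoplus_{\alpha>0}R\Gamma(C,L_{-\alpha})$, where $c_1(L_{-\alpha})=-\alpha(w\boldsymbol\varphi)$. It has no $T$-fixed part. By [GP], the contribution to $\iota_\lambda^*\Phi_d(h)$ is therefore $h(w\boldsymbol\varphi)$ divided by its equivariant Euler class.

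For a line bundle $L$ with first Chern class $\mathbf u=u+\boldsymbol\upsilon+k\omega$, Grothendieck–Riemann–Roch gives
$$
e\bigl(-R\Gamma(C,L)\bigr)=u^{g-1-k}\exp\Bigl(-\frac1{2u}\int_C\boldsymbol\upsilon^2\Bigr)=u^{g-1}\exp\Bigl(-\int_C(\mathbf u\log\mathbf u-\mathbf u)\Bigr).
$$
Multiplying over the positive roots, we obtain exactly the leading term of the $w$-th summand of (5). $\Box$

**4.3 Remark.** For fixed $\lambda$ and $h$, only finitely many of the classes $\iota_\lambda^*\Phi_d(h)$ are nonzero. For we must have $d\in w\lambda-\Lambda_+$ for some $w$, and $\Phi_d(h)$ must have nonnegative degree. So each coefficient in $s,\tau$ of $q^\lambda\iota_\lambda^*Z$ is a polynomial in $\varphi$, $\boldsymbol\psi$ and the $q_i^{\pm1}$.

## 5. Evaluating the relations

Formula (5) is an expansion at $q=0$, and its summands have poles on the root hyperplanes. To express it in the Atiyah–Bott generators we shall expand instead at $\varphi=0$. The necessary regularity comes from applying the formula to a curve of genus zero.

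### 5.1 Genus zero

Let
$$
Y=\{(x,\varphi,q)\mid H(x,q)=P(\varphi)\}\subset\mathfrak t\times\mathfrak t\times(\mathbf C^*)^n .
$$
This is finite and flat of degree $|W|$ over the space of $(\varphi,q)$, and its fibre over $\varphi=0$ is $Y_0$. Every component of $Y$ dominates the base. So an identity between rational functions on $Y$ may be checked on the sheets $x=y_w$ near $q=0$.

For example, $\partial_tx$ is a symmetric matrix on these sheets, and therefore on every branch. Each $x_\nu(q)$ is homogeneous of degree $1-|\nu|$, so Euler's identity gives $\partial_t\langle2\rho,x_\nu\rangle=(1-|\nu|)x_\nu$. This proves that $\partial_tS=x$.

For $\lambda\in\Lambda$, let $\partial_\lambda$ denote differentiation with respect to $\varphi$ in the direction $\lambda$. On the sheet $x=y_w$ define
$$
z_\lambda=q^\lambda\exp\bigl(-\partial_\lambda[F(w\varphi,t)]\bigr)
=q^{\lambda-w\lambda}\prod_{\alpha>0}\bigl(-\alpha(w\varphi)\bigr)^{\langle\alpha,w\lambda\rangle}\,\bigl(1+O(q)\bigr).
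$$
Then $q^{-\lambda}z_\lambda$ is homogeneous of degree zero, and
$$
z_{\lambda+\mu}=z_\lambda z_\mu,\qquad\partial_t\log(q^{-\lambda}z_\lambda)=-\partial_\lambda x. \tag{7}
$$

**5.1 Lemma.** *Each $z_\lambda$ extends to an invertible regular function on $Y$. Its restriction $\varepsilon_\lambda$ to $Y_0$ is a determination of $q^\lambda$, equal to $q^\lambda$ when $\lambda\in\Lambda_0$. On each branch, near $\varphi=0$,*
$$
z_\lambda=\varepsilon_\lambda\exp\bigl(-\partial_\lambda[S(P(\varphi),t)]\bigr).
$$

*Proof.* The statement does not involve the curve, so we may take $C=\mathbf P^1$. Then $\mathcal A=\mathbf C[a,f]$, and $\iota_\lambda^*$ is the substitution $a=P(\varphi)$, $f=\partial_\lambda P(\varphi)$. For a polynomial $h(x)$, proposition 4.2 says that
$$
\sum_{\rm sheets}\frac{h\,z_\lambda}{J}=\sum_dq^{\lambda-d}\,\iota_\lambda^*\Phi_d(h).
$$

The residue pairing $(h,h')\mapsto\sum hh'/J$ of a finite flat complete intersection is perfect. Choose a basis $h_l(x)$ of $\mathbf C[x,q]$ over $\mathbf C[H,q]$, and let $h_l^*\in\mathbf C[x,q]$ be the dual basis. Then
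$$
z_\lambda=\sum_lh_l^*\sum_dq^{\lambda-d}\,\iota_\lambda^*\Phi_d(h_l). \tag{8}
$$
By remark 4.3 this is a regular function on $Y$, and by (7) its inverse is $z_{-\lambda}$.

Now fix a branch, and suppose first that $\lambda\in\Lambda_0$. By (8) and lemma 2.2 there is a power series $\zeta(a,f)$, independent of $\lambda$ and with coefficients analytic in $q$, such that
$$
q^{-\lambda}z_\lambda=\zeta\bigl(P(\varphi),\partial_\lambda P(\varphi)\bigr).
$$
Taking $\lambda=0$ gives $\zeta(a,0)=1$. We may therefore write
$$
\log\zeta=-\sum_jf_j\,p_j(a,q)+O(f^2).
$$

Since all $n_j\geq 2$, each $\partial_\lambda P_j$ vanishes at $\varphi=0$. Hence every Taylor coefficient in $\varphi$ of $\log(q^{-\lambda}z_\lambda)$ is a polynomial in $\lambda$. By (7) this polynomial is additive on $\Lambda_0$, so it is linear. The terms $O(f^2)$ therefore contribute nothing, and
$$
q^{-\lambda}z_\lambda=\exp\Bigl(-\sum_jp_j\,\partial_\lambda P_j\Bigr). \tag{9}
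$$

From (7) and (9) we get $\partial_tp_j=\partial x/\partial a_j$. So $p_j-\partial S/\partial a_j$ is a power series in $a$ alone. Both of its terms are homogeneous of degree $1-n_j<0$, and hence it vanishes. This proves the lemma for $\lambda\in\Lambda_0$.

In general choose $k>0$ with $k\lambda\in\Lambda_0$. The $k$-th power of $z_\lambda\exp(\partial_\lambda[S(P(\varphi),t)])$ is then $q^{k\lambda}$. So this function is a determination of $q^\lambda$, independent of $\varphi$. Putting $\varphi=0$ identifies it with $\varepsilon_\lambda$. $\Box$

### 5.2 Arbitrary genus

**5.2 Proposition.** *For every $d\in c$,*
$$
q^dZ=\sum_{\rm branches}\varepsilon_d\,J^{g-1}\exp\Bigl(-\int_CS(\mathbf a,\mathbf t)\Bigr).
$$
*In particular the right side is a power series in $a,b,f,s,\tau$ whose coefficients are Laurent polynomials in $q$, and its constant term $R_d$ equals $Z_d$.*

*Proof.* By lemma 2.2 the left side is such a power series. Work near a general value of $q$. By lemma 2.1 it is enough to compare the two sides after applying each $\iota_\lambda^*$, $\lambda\in c$.

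Writing $F_w=F(w\varphi,t)$, proposition 4.2 reads
$$
q^d\iota_\lambda^*Z=\sum_{\rm sheets}q^{d-\lambda}z_\lambda\,J^{g-1}\exp\Bigl(-\langle s,x\rangle-\frac12\int_C(\boldsymbol\psi\cdot\partial_\varphi+\boldsymbol\tau\cdot\partial_t)^2F_w\Bigr). \tag{10}
$$
The second derivatives of $F_w$ are $\partial_tx$, $\partial_\varphi x$ and $-\partial_\varphi\log z_\mu$, for $\mu\in\Lambda$. By lemma 5.1 these are rational functions on $Y$, regular wherever $J\neq0$.

Take the coefficient in (10) of any monomial in $s,\tau,\boldsymbol\psi$. The left side is a polynomial in $\varphi,q^{\pm1}$, by remark 4.3. The right side is the trace of a rational function on $Y$. The identity therefore remains valid near $\varphi=0$, where the sheets are the branches.

There, by lemma 5.1 and the equation $\partial_tS=x$, the rational functions just listed are the second derivatives of $S(P(\varphi),t)$. Moreover
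$$
q^{d-\lambda}z_\lambda=\varepsilon_d\exp\bigl(-\partial_\lambda[S(P(\varphi),t)]\bigr).
$$
So each summand of (10) equals $\varepsilon_dJ^{g-1}\exp\bigl(-\int_CS(P(\boldsymbol\varphi),\mathbf t)\bigr)$, as required. $\Box$

We can now give the main result.

**5.3 Theorem.** *Let $G$ be any almost simple group, $c\in\pi_1(G)$ any topological type, and $C$ a curve of any genus. For $d\in c$, the coefficient of each monomial in $s,\tau$ in the series $R_d$ of (1) is a polynomial in the classes $a_j,b_j^k,f_j$.*

1. *$H^*(\mathcal M^{ss})=\mathcal A/I$, where the ideal $I$ is the linear span of the coefficients of those $R_d$ for which $\langle\varpi_i,d\rangle>0$ for some $i$.*

2. *The kernel of restriction from $\mathcal A$ to the stable locus is the linear span of the coefficients of those $R_d$ for which $\langle\varpi_i,d\rangle\ge0$ for some $i$.*

*Proof.* By proposition 5.2 the coefficients of $R_d$ span $\operatorname{im}\Phi_d$. Every reduction to a parabolic subgroup refines to a Borel reduction. So a bundle is semistable (respectively stable) if and only if all its Borel reductions satisfy $\langle\varpi_i,d\rangle\le0$ (respectively $<0$) for all $i$. Both conditions are open, and the theorem follows from proposition 2.3. $\Box$

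**5.4 Remark.** For $g\ge2$ the stable locus has the cohomology of its coarse moduli space. Restriction from $\mathcal A$ need not be surjective, but by (2) its image is the pure part $\bigoplus_kW_kH^k$. Part 2 is therefore a presentation of this subring for the moduli space of stable $G$-bundles.

## 6. Examples

Rescaling the $q_i$, or the volume form used to define $J$, multiplies each $R_d$ by a nonzero constant. We use this freedom below.

**6.1 Example. $G=SL_2$ or $PGL_2$.** Here $H=x^2-q$, the branches are $x=\pm\sqrt{a+q}$, and $J=2x$. With $u=1/x$ one finds
$$
\frac{\partial S}{\partial a}=-\sum_{l\ge0}\frac{a^lu^{2l+1}}{2l+1},\qquad
\frac{\partial^2S}{\partial a^2}=\frac12\sum_{l\ge1}\frac{a^{l-1}u^{2l+1}}{2l+1}.
$$
Put $\Gamma=-\frac14\int_C\mathbf b^2$. At $s=\tau=0$ the exponential in (1) is
$$
E(u)=\exp\Bigl(fu+(fa+\Gamma)\sum_{l\ge1}\frac{a^{l-1}u^{2l+1}}{2l+1}\Bigr).
$$
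The constant term in $q$ is a residue against $dq/q=2x\,dx/(x^2-a)$. So the coefficient of $s^k$ in $R_d|_{\tau=0}$ is a nonzero multiple of the coefficient of $u^{2d+g-1+k}$ in
$$
(1-au^2)^{d-1}E(u).
$$

In odd degree the first destabilising value is $d=\frac12$. Writing $(1-au^2)^{-1/2}E(u)=\sum\zeta_mu^m/m!$, we obtain the relations $\zeta_m=0$ for $m\ge g$, where
$$
\zeta_{m+1}=f\zeta_m+m^2a\,\zeta_{m-1}+m(m-1)\Gamma\,\zeta_{m-2}.
$$
Up to normalisation of the generators, this is the recursion of [Ba], [KN], [ST], [Z]. In even degree, $d=1$ gives the vanishing of the coefficients of $E(u)$ beyond $u^g$; compare [Ki].

**6.2 Example. $G=SO_{2n+1}$ or $\mathrm{Spin}_{2n+1}$.** Take the $\mathbf a_j$ to be the Pontryagin classes. Let $L$ be the $2n\times2n$ tridiagonal matrix with all superdiagonal entries 1, and with diagonal and subdiagonal
$$
(x_1,\dots,x_n,-x_n,\dots,-x_1),\qquad-(q_1,\dots,q_{n-1},q_n,q_{n-1},\dots,q_1).
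$$
The branches are the solutions of
$$
\det(v-L)=v^{2n}-a_1v^{2n-2}+\dots+(-1)^na_n,
$$
regarded as an identity in $v$.

The degrees are the vectors $d\in\mathbf Z^n$ with $\sum d_i\equiv w_2$ mod 2, and $R_d$ gives relations on the semistable locus whenever some partial sum $d_1+\dots+d_i$ is positive. When $w_2=0$ the presentation is the same for the orthogonal and spin groups.

When $w_2=1$ the monomial $q^d$ involves $\sqrt{q_n}$. If $L_k$ denotes the leading $k\times k$ minor of $L$, then $\det L=(-1)^n(L_n^2-q_nL_{n-1}^2)$. The determination on $Y_0$ is therefore $\sqrt{q_n}=L_n/L_{n-1}$.
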